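\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\bA}{\mathbf A}
\newcommand{\bB}{\mathbf B}
\newcommand{\bC}{\mathbf C}
\newcommand{\bE}{\mathbf E}
\newcommand{\bF}{\mathbf F}
\newcommand{\bH}{\mathbf H}
\newcommand{\bJ}{\mathbf J}
\newcommand{\bL}{\mathbf L}
\newcommand{\bM}{\mathbf M}
\newcommand{\bR}{\mathbf R_\perp}
\newcommand{\be}{\mathbf e}
\newcommand{\bff}{\mathbf f}
\newcommand{\bg}{\mathbf g}
\newcommand{\bn}{\mathbf n}
\newcommand{\bu}{\mathbf u}
\newcommand{\bx}{\mathbf x}
\newcommand{\bs}{\boldsymbol\sigma}
\newcommand{\bd}{\boldsymbol\delta}
\newcommand{\bl}{\boldsymbol\ell}
\newcommand{\bG}{\boldsymbol\Gamma}
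\newcommand{\CG}{\mathcal G}
\newcommand{\CP}{\mathcal P}
\newcommand{\wK}{\widetilde K}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Imag}{Im}

\title{Two-dimensional composites of two anisotropic phases are universal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Two-dimensional composites of two anisotropic phases are shown to be as general as composites of any number of phases. Given $N$ phases we construct two phases, carrying more coupled potentials, from whose $G$-closure the $G$-closure of the $N$ phases is recovered exactly. The quasiconvex hull of any compact semialgebraic set of $2\times m$ matrices can be recovered in the same way. As a consequence there is a fixed pair of phases for which no algorithm decides whether a translation bound is attained at a given loading, and whose $G$-closure is not described by finitely many algebraic, exponential and logarithmic inequalities. The obstruction is already present in ordinary conductivity: no algorithm decides whether four given rational functions are the first four terms in the weak-contrast expansion of a two-phase conductivity function $\bs^*(\bs_1,\bs_2)$. The proofs rest on a rigidity property of certain laminates of rank two.
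\end{abstract}

\section{Introduction}

A two-dimensional periodic composite of $N$ phases, carrying $m$ coupled potentials, is governed by the equations
\begin{equation}\label{eq:cell}
\bJ=\bL(\bx)\bE,\qquad \nabla\cdot\bJ=0,\qquad \bE=\bE_0+\nabla\bu,\qquad
\bL(\bx)=\sum_{j=1}^N\chi_j(\bx)\bL_j .
\end{equation}
Here $\bE$ and $\bJ$ are $2\times m$ matrix-valued fields, $\bu$ is periodic on the unit square, $\chi_j$ is the indicator function of phase $j$, and each tensor $\bL_j$ is real with positive definite symmetric part. Writing $\av{\cdot}$ for the cell average, the effective tensor is defined by $\av{\bJ}=\bL^*\bE_0$. The closure of the set of all effective tensors is the $G$-closure $G(\bL_1,\dots,\bL_N)$. When the volume fractions $f_j=\av{\chi_j}$ are also recorded, we write $\CG(\bL_1,\dots,\bL_N)$ for the closure of the set of pairs $(\bff,\bL^*)$. For $m=1$ and $N=2$ the tensors are conductivities, and each geometry defines a function $\bs^*(\bs_1,\bs_2)$ of the two conductivity matrices. By a \emph{conductivity function} we mean such a function, or a pointwise limit of such functions.

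Can these sets and functions be characterized when there are only two phases? Milton \cite{Milton18} obtained finite matrix representations of the operators in this problem, for geometries with a reflection symmetry. They give approximations to $\bs^*(\bs_1,\bs_2)$ and to $\bL^*(\bL_1,\bL_2)$. He asked whether the parameters in them can be chosen freely, or whether geometries impose further restrictions. The hope was that two phases are special: the geometry enters through a single projection, and several two-phase problems have complete solutions. It is now known that hierarchical laminates do not give everything \cite{Bogdan}. That still leaves the possibility of completing the theory with further microstructures and further inequalities.

We show that two phases are not special, and that no finite description of this kind exists. There are four results.
\begin{itemize}
\item Every problem with finitely many affine wells, under a natural ellipticity condition, reduces exactly to a problem with two wells. So does every problem whose set of wells is compact and semialgebraic (Theorem~\ref{th:wells}).
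\item The set $\CG(\bL_1,\dots,\bL_N)$ is given by an explicit formula in terms of the $G$-closure of two phases (Theorem~\ref{th:G}).
\item For one fixed pair of phases, attainability of a translation bound is undecidable, and the $G$-closure is not semialgebraic (Theorem~\ref{th:undec}).
\item With a single potential, it is undecidable whether a given expansion to fourth order in the contrast belongs to a conductivity function (Theorem~\ref{th:scalar}).
\end{itemize}
The first three results use many coupled potentials, as in Problems 1 and 2 of \cite{Milton21}. The fourth concerns the function $\bs^*(\bs_1,\bs_2)$ itself.

The idea is to replace each of the $N$ phases by a laminate of rank two, made from equal amounts of two phases. The directions of the finest layers tell which of the $N$ phases is being imitated. These laminates all have the same volume fraction, so the large-scale geometry is invisible in the spectrum of the indicator function, and can be arbitrary. It reappears when the layer direction is read off by a Fourier multiplier and the result is multiplied by the phase sign. The main work is the converse. We must show that \emph{every} two-phase geometry that passes certain linear tests determines a partition of the cell into $N$ phases.

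\section{A review of earlier work}

For two isotropic conductors the $G$-closure at fixed volume fraction was found by Lurie and Cherkaev \cite{LC} and by Murat and Tartar \cite{MT}. In two dimensions the whole function of the two scalar conductivities has been characterized, and laminates generate it \cite{Milton86}. This also solves the coupled field problem for two isotropic phases with any number of potentials \cite{CG,CM95}. Laminates likewise generate the conductivity functions of two-dimensional polycrystals \cite{CM94}. For two quadratic wells with equal moduli the relaxed energy was computed by Kohn \cite{Kohn}. His analysis rests on the fact that the second-order term in a weak-contrast expansion is governed by a positive measure on directions, and that laminates realize all such measures. Two well-ordered anisotropic conductors were treated by Grabovsky \cite{Grabovsky}.

With many phases, \v{S}ver\'ak's example \cite{Sverak} shows that laminates are insufficient; see Section 31.9 of \cite{MiltonBook}. Whether they suffice for two phases in the plane was asked in Problems 1, 2 and 5 of \cite{Milton21}. The work closest to ours is that of Bogdan \cite{Bogdan}. He shows that laminates suffice for two fixed phases and one potential, and that they fail for two potentials. He credits Cao with the first negative answers to Problems 1 and 2. He also exhibits a checkerboard whose conductivity function differs from those of all laminates at third order in the contrast. In Section~\ref{sec:scalar} we use, as he does, contrasts of rank one and analytic continuation in the reference conductivity to isolate single directions. These results separate particular geometries from laminates. They do not give a reduction from $N$ phases to two.

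Our tools have several sources. Lemma~\ref{lem:heat} is a form of M\"uller's theorem on separately convex functions \cite{Muller}, and is a counterpart of the bi-martingales of Aumann and Hart \cite{AH}. We prove it by differentiating along the heat flow, a technique familiar from \cite{PV}. The infinite laminate of Section~\ref{sec:undec} is modelled on Tartar's four-point configuration \cite{Tartar93}. Hilbert's tenth problem was used to obtain undecidability of extremal inequalities, for graphs, by Hatami and Norine \cite{HN}.

\section{Wells, and fields oscillating in prescribed directions}\label{sec:prelim}

A \emph{null Lagrangian} will mean a linear combination $T$ of the $2\times2$ minors of a $2\times m$ matrix. It satisfies $\av{T(\bF+\nabla\bu)}=T(\bF)$ for periodic $\bu$. Let $d_K$ denote the distance to a closed set $K\subset\R^{2\times m}$. The hull $K^{qc}$ consists of those $\bF$ for which there are periodic gradients $\bE^n=\bF+\nabla\bu^n$ with $d_K(\bE^n)\to0$ in $L^2$. We call such a sequence an \emph{approximate solution} with mean $\bF$.

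A \emph{splitting} with normal $\bn$ replaces a matrix $\bA$ by finitely many weighted matrices $\bA+\bn\otimes\mathbf b_i$ having mean $\bA$. A \emph{finite laminate} is a distribution of matrices obtained from one matrix by finitely many splittings. The hull $K^{rc}$ consists of those $\bF$ that are the mean of finite laminates on which the average of $d_K^2$ is arbitrarily small. The two hulls are the zero sets of the quasiconvex envelope $Qd_K^2$ and the rank-one convex envelope $Rd_K^2$. Each finite laminate is the limiting distribution of uniformly bounded periodic gradients with the same mean, so $K^{rc}\subset K^{qc}$. For these standard facts see \cite{Dacorogna}.

A \emph{well} is an affine subspace $V_j=\bA_j+V_j^0$ of $\R^{2\times m}$. A finite union of wells is an \emph{elliptic system} if one null Lagrangian $T$ is positive definite on all the linear spaces $V_j^0$. Any finite set is an elliptic system.

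\begin{lemma}\label{lem:equi}
If $\bE^n$ is an approximate solution for an elliptic system, then $|\bE^n|^2$ is equi-integrable.
\end{lemma}

\begin{proof}
Let $V_{j(\bx)}$ be a well nearest to $\bE^n(\bx)$. For large $C$ each form $T+C\dist^2(\cdot,V_j^0)$ is positive definite. So the functional $\bu\mapsto\av{C\dist^2(\bF+\nabla\bu,V_{j(\bx)})}$ differs by the constant $T(\bF)$ from one with a uniformly convex quadratic integrand. By Meyers' estimate \cite{Meyers}, which holds equally for such systems, the gradient of its minimizer is bounded in $L^p$ for some $p>2$, independently of the geometry. By uniform convexity the $L^2$ distance from $\nabla\bu^n$ to that gradient is at most a constant times $\|d_K(\bE^n)\|_2$.
\end{proof}

Let $\wK\subset\R^{2\times m'}$ with $m'>m$, and write $(\bF,0)$ for $\bF$ followed by zero columns. We say that $\wK$ \emph{represents} $K$ if the following hold.
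\begin{itemize}
\item[(R1)] For each $\bF\in K$, the matrix $(\bF,0)$ is the mean of a finite laminate supported in $\wK$.
\item[(R2)] The first $m$ columns of any approximate solution for $\wK$ with a mean of the form $(\bF,0)$ are an approximate solution for $K$.
\end{itemize}

\begin{lemma}\label{lem:rep}
If $\wK$ represents $K$, then
\begin{equation}\label{eq:section}
K^{qc}=\{\bF:(\bF,0)\in\wK^{qc}\},\qquad K^{rc}=\{\bF:(\bF,0)\in\wK^{rc}\}.
\end{equation}
\end{lemma}

\begin{proof}
Translating the laminates in (R1) gives $Qd_{\wK}^2(\bF,0)\le Rd_{\wK}^2(\bF,0)\le d_K^2(\bF)$ for every $\bF$. The first function is quasiconvex in $\bF$ and the second is rank-one convex, so they lie below $Qd_K^2$ and $Rd_K^2$ respectively. This gives both inclusions $\subset$. The other inclusion for $K^{qc}$ is immediate from (R2). For $K^{rc}$, approximate the laminates by periodic gradients and apply (R2), noting that the first $m$ columns of a finite laminate again form a finite laminate.
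\end{proof}

An $L^2$-bounded sequence $f^n$ of real periodic fields, possibly vector-valued, \emph{has direction $\bn$} if $\bn\otimes f^n-\nabla\phi^n\to0$ in $L^2$ for some periodic $\phi^n$. Equivalently, after a change tending to zero in $L^2$, the field $f^n$ has mean zero and its Fourier spectrum lies within an angle $\epsilon_n\to0$ of $\pm\bn$. We always make this change, and usually omit the index $n$.

Suppose that $Z=\bar z+(X,Y)$, where $\bar z$ is constant, $X$ has direction $\be_1$, and each component of $Y$ has a direction not parallel to $\be_1$. Suppose also that $|Z|^2$ is equi-integrable. For any periodic $f$ put
\[
f(t)=\exp\bigl[t(\epsilon_n\partial_1^2+\partial_2^2)\bigr]f,
\]
and let $\|\cdot\|_*$ and $\|\cdot\|_{*,1}$ be the $L^2$ and $L^1$ norms over $(\bx,t)\in[0,1]^2\times(0,\infty)$. Then
\begin{equation}\label{eq:small}
\|\partial_2f(t)\|_*\le\|f\|_2,\qquad \|\partial_2X(t)\|_*\to0 .
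\end{equation}
These estimates and the next lemma are proved in the Appendix. A function of $z=(X,Y)$ is \emph{biaffine} if it is affine in each of $X$ and $Y$ separately.

\begin{lemma}\label{lem:heat}
Along a subsequence the distribution of $Z$ converges to a probability measure $\nu$. There is also a finite positive measure $\mu$ on pairs $(z,\tau)$, where $\tau$ is a unit vector of the form $(\tau_X,0)$ or $(0,\tau_Y)$, with the following properties.
\begin{itemize}
\item[\rm(a)] Let $\Phi\in C^2$ satisfy $|\Phi|\le C(1+|z|^2)$. If $|\partial_\tau\Phi|\le C(1+|z|)$ and $\partial_\tau^2\Phi\ge0$ $\mu$-a.e., then
\begin{equation}\label{eq:ito}
\int\Phi\,d\nu-\Phi(\bar z)=\int\partial_\tau^2\Phi(z)\,d\mu(z,\tau).
\end{equation}
\item[\rm(b)] If $\beta\in C^2$, $\beta(\bar z)=0$, and $\partial_\tau\beta=\partial_\tau^2\beta=0$ $\mu$-a.e., then $\beta=0$ both $\nu$-a.e.\ and $\mu$-a.e.
\item[\rm(c)] If $\beta$ is biaffine and vanishes $\nu$-a.e., then for $\mu$-a.e.\ $(z,\tau)$ it vanishes on the whole line $z+\R\tau$.
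\item[\rm(d)] For bounded continuous $g$, $\ \|g(Z(t))\cdot\partial_2Y(t)\|_*^2\to\int(g(z)\cdot\tau_Y)^2\,d\mu$.
\end{itemize}
\end{lemma}

One may think of $\mu$ as recording the points at which splittings take place, and the directions in which they go. The lemma applies to all geometries, whether laminated or not.

\section{Replacing any number of wells by two}\label{sec:two}

In this section we first write down the two wells and check that they are elliptic. We then prove the rigidity property that gives (R2), and finally extend the construction to curved sets of wells. Theorem~\ref{th:wells}, at the end, collects the results.

Let $K=V_1\cup\dots\cup V_N\subset\R^{2\times m}$ be an elliptic system, with null Lagrangian $T$. For $k\in I=\{\pm1,\dots,\pm N\}$ put
\begin{equation}\label{eq:nk}
q_k=2^{N+k},\qquad \bn_k=(q_k,1),\qquad
\widehat V_k=\{(\theta,\theta\bA_{|k|}+\mathbf G):\theta\in\R,\ \mathbf G\in V_{|k|}^0\}.
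\end{equation}
The differences $q_k-q_l$, for $k\ne l$, are distinct nonzero integers. Regard $\widehat V_k$ as a subspace of $\R^{1+2m}$. The two wells $V_+$ and $V_-$ consist of the matrices
\begin{equation}\label{eq:wells}
\bigl(\bF,\ \be_1\otimes X,\ (\bn_k\otimes Y_k)_{k\in I}\bigr)
\quad\text{with}\quad
Y_k\in\widehat V_k,\quad \sum_kY_k=\pm(1,\bF),\quad \sum_kkY_k=\pm X,
\end{equation}
the upper signs being taken for $V_+$. We write $Y_k=(o_k,\bF_k)$, and let $\rho$ be the first component of $X$.

The linear spaces parallel to $V_\pm$ are parametrized by the $Y_k\in\widehat V_k$ with $\sum_ko_k=0$, and on them $\bF=\pm\sum_k\bF_k$. For $k\ne l$, the product of a component of $Y_k$ and a component of $Y_l$ is a multiple of a minor of \eqref{eq:wells}. Hence, writing $T(\cdot,\cdot)$ for the symmetric bilinear form of $T$, there is one null Lagrangian whose restriction to both spaces is
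\[
T(\bF)-\sum_{k\ne l}\bigl[T(\bF_k,\bF_l)+Co_ko_l\bigr]=\sum_k\bigl[T(\bF_k)+Co_k^2\bigr].
\]
This is positive definite for large $C$. So $V_+\cup V_-$ is elliptic.

To verify (R1), let $\bF\in V_j$. Split $(\bF,0)$, with normal $\be_1$, into equal parts on which $X=k(1,\bF)$ with $k=j$ and $k=-j$. Split the part labelled $k$, with normal $\bn_k$, into equal parts on which $Y_k=\pm(1,\bF)$. These lie in $V_\pm$. In this laminate only one $Y_k$ is nonzero at each point. The next proposition says that this feature is forced.

\begin{proposition}\label{prop:rigid}
Let $s$ be a sequence of functions with values $\pm1$. Let $X$ have direction $\be_1$, let $Y_k$ have direction $\bn_k$ and first component $o_k$, and suppose the squares of these fields are equi-integrable. If
\begin{equation}\label{eq:hyp}
\sum_ko_k-s\to0,\qquad \sum_kkY_k-sX\to0\qquad\text{in }L^2,
\end{equation}
then $|Y_k|\,|Y_l|\to0$ in measure whenever $k\ne l$.
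\end{proposition}

\begin{proof}
It suffices to argue along subsequences, so we apply Lemma~\ref{lem:heat} to $X$ and $Y=(Y_k)$, with $\bar z=0$. Fix any one component, and denote this component of $X$ and of $Y_k$ by $a$ and $w_k$. For the first component these are $\rho$ and $o_k$. The biaffine function $\sum kY_k-X\sum o_k$ vanishes $\nu$-a.e. By Lemma~\ref{lem:heat}(c), $\mu$-a.e.\ we have
\begin{equation}\label{eq:tangent}
\sum_ko_k=0\quad\text{if }\tau=(\tau_X,0),\qquad\qquad
\sum_kk\,\tau_{w_k}=a\sum_k\tau_{o_k}\quad\text{in all cases}.
\end{equation}
Our first aim is to show that $w_k$ moves only where $\rho=k$.

\emph{Step 1: restriction to a narrow band of frequencies.}
Let $b$ be $a(t)$ truncated at the levels $\pm R$, where $R\ge N+1$. By \eqref{eq:small}, \eqref{eq:hyp}, \eqref{eq:tangent} and Lemma~\ref{lem:heat}(d),
\[
\limsup_n\Bigl\|\sum_kk\,\partial_2w_k(t)-b\,\partial_2s(t)\Bigr\|_*\le\eta(R),
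\qquad \eta(R)^2=\int_{|a|>R}\Bigl(\sum_kk\tau_{w_k}\Bigr)^2d\mu ,
\]
and $\eta(R)\to0$ as $R\to\infty$. Let $\gamma=1/(10\max q_k)$. Fix $\kappa>0$ and a smooth function $0\le\psi\le1$ supported in $[\kappa,(1+\gamma)\kappa]$. Denoting the frequency by $(\xi_1,\xi_2)$, let $P$ be the Fourier multiplier $\psi(\sqrt t\,\xi_2)$, and put
\[
U_k=P\partial_2o_k(t),\qquad W_k=kP\partial_2w_k(t),\qquad U=\sum_kU_k,\qquad W=\sum_kW_k .
\]
All these are bounded in $\|\cdot\|_*$. The operator $P$ is convolution in $x_2$ with a kernel whose first absolute moment is $C\sqrt t$. Since $|s|=1$ we have $|\partial_2s(t)|\le t^{-1/2}$. Therefore, by \eqref{eq:small},
\[
\|P(b\,\partial_2s(t))-bP\partial_2s(t)\|_*\le C\|\partial_2b\|_*\le C\|\partial_2a(t)\|_*\to0 ,
\]
and it follows that
\begin{equation}\label{eq:WbU}
\limsup_n\|W-bU\|_*\le\eta(R).
\end{equation}

\emph{Step 2: use of the fact that $b$ is real.}
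We have $\Imag(W\overline U)=\Imag[(W-bU)\overline U]$, and the left side does not depend on $R$. So \eqref{eq:WbU} shows that
\begin{equation}\label{eq:im}
2i\Imag(W\overline U)=\sum_{k,l}\bigl(W_k\overline{U_l}-U_k\overline{W_l}\bigr)\to0
\quad\text{in }\|\cdot\|_{*,1}.
\end{equation}
For large $n$, the quantity $\sqrt t\,\xi_1/\kappa$ is within $1/8$ of $q_k$ on the spectra of $U_k$ and $W_k$. On the spectrum of the $(k,l)$ term in \eqref{eq:im} it is thus within $1/4$ of $q_k-q_l$. These differences are distinct nonzero integers for $k\ne l$. So each such term is extracted from the sum by convolution in $x_1$ with a kernel whose $L^1$ norm is independent of $t$ and $n$. Hence
\begin{equation}\label{eq:cross}
\|W_k\overline{U_l}-U_k\overline{W_l}\|_{*,1}\to0\qquad(k\ne l).
\end{equation}
For the first component $W_k=kU_k$, and \eqref{eq:cross} gives $\|U_kU_l\|_{*,1}\to0$. For any component we have the pointwise inequality
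\[
|W_kU_l|\le|U_kU_l|^{1/2}|W_kW_l|^{1/2}+|W_k\overline{U_l}-U_k\overline{W_l}|,
\]
so $\|W_kU_l\|_{*,1}\to0$ as well. Moreover $W_k$ and $W_l$ have disjoint spectra, and are orthogonal. As $|b|\le R$, all the cross terms in $\|\sum_k(W_k-bU_k)\|_*^2$ tend to zero. Thus \eqref{eq:WbU} improves to
\begin{equation}\label{eq:each}
\limsup_n\|W_k-bU_k\|_*\le\eta(R)\qquad\text{for each }k.
\end{equation}

\emph{Step 3: removal of the band.}
Put $h_k=\min\{1,|\rho(t)-k|\}$. For the first component $|k-b|\ge h_k$. So \eqref{eq:each}, with $R\to\infty$, gives $\|h_kU_k\|_*\to0$. For any component we then have $\limsup\|h_kW_k\|_*\le\eta(R)$ for every $R$, and hence $\|h_kW_k\|_*\to0$.

Now take finitely many functions $\psi$ of the above kind, with sum at most one, and equal to one on $[1/r,r]$. Complex conjugation takes care of negative $\xi_2$. By Parseval's identity, the part of $\partial_2w_k(t)$ left over has squared norm at most $(r^{-2}+e^{-2r^2})\|w_k\|_2^2$. Letting $r\to\infty$ gives $\|h_k\partial_2w_k(t)\|_*\to0$. By Lemma~\ref{lem:heat}(d),
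\begin{equation}\label{eq:only}
\tau_{w_k}=0\quad\text{$\mu$-a.e.\ on }\{\rho\ne k\}.
\end{equation}

\emph{Step 4: conclusion.}
Choose smooth functions $\phi_k$ with disjoint supports and with $\phi_k(l)=\delta_{kl}$ for $k,l\in I$. Consider
\[
\beta=kw_k-a\,\phi_k(\rho)\sum_lo_l .
\]
For $\mu$-a.e.\ $(z,\tau)$ this function is constant on the line $z+\R\tau$. When $\tau=(\tau_X,0)$ this is because $\sum o_l=0$ on the line. When $\tau=(0,\tau_Y)$ the function is affine on the line. By \eqref{eq:tangent} its slope is $\sum_l(\delta_{kl}-\phi_k(\rho))\,l\,\tau_{w_l}$, and every term vanishes by \eqref{eq:only}. Lemma~\ref{lem:heat}(b) gives $\beta=0$ $\nu$-a.e. The component was arbitrary, so $Y_k=0$ $\nu$-a.e.\ where $\phi_k(\rho)=0$. As the supports of the $\phi_k$ are disjoint, at most one $Y_k$ is nonzero.
\end{proof}

We can now verify (R2). Take an approximate solution for $V_+\cup V_-$ with mean $(\bF,0)$, and project it at each point onto a nearest well, $V_s$ say. By Lemma~\ref{lem:equi}, the resulting fields $X$ and $Y_k$ satisfy the hypotheses of Proposition~\ref{prop:rigid}. In any limiting distribution at most one $Y_k$ is nonzero. The first $m$ columns $\bE$ then satisfy $(1,\bE)=\pm Y_k\in\widehat V_k$, which means $\bE\in V_{|k|}$. So $d_K(\bE)\to0$ in measure, and by equi-integrability in $L^2$. Thus $V_+\cup V_-$ represents $K$.

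Next let $K$ be a compact semialgebraic set. It is a finite union of sets defined by nonstrict polynomial inequalities \cite[Theorem 2.7.2]{BCR}. Turn the inequalities into equations with bounded slack variables, multiply sums of squares to form the union, and treat monomials as new variables. This gives
\[
K=\{\Lambda\hat\omega:\ \omega\in\Delta,\ \mathcal B(\hat\omega,\hat\omega)=0\},\qquad \hat\omega=(1,\omega),
\]
where $\Delta$ is a simplex, $\Lambda$ is linear, and $\mathcal B$ is a vector-valued bilinear form. We represent $K$ by wells made of matrices $(\bF,\be_1\otimes X,\be_2\otimes Y)$, with $X=(X_1,X_2,X_3)$ and $Y=(Y_1,Y_2)$, where $Y_1$ is a scalar. On each well the first component of $X_1$ is a fixed sign $\varsigma=\pm1$, and $\bF=\varsigma\Lambda X_1$. For each sign there is one well on which
\[
Y=-(1,X_1),\qquad X_2=0,\qquad X_3=0,
\]
and, for each vertex $\kappa$ of $\Delta$, one on which
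\[
Y=(1,X_1),\qquad X_2=\varsigma\hat\kappa-X_1,\qquad X_3=\mathcal B(\hat\kappa,X_1).
\]
The parallel linear spaces are parametrized by $X_1$. On all of them the null Lagrangian $-(X_1+2X_2)\cdot Y_2$ equals $|X_1|^2$, so the system is elliptic. For (R1), with $\bF=\Lambda\hat\omega$, split first into $X_1=\pm\hat\omega$ and then into $Y=\pm(1,X_1)$. Where $Y_1=1$, split once more, using the barycentric coordinates of $\omega$ as weights.

For (R2), apply Lemma~\ref{lem:heat} with $\bar z=0$. By part (c), $\mu$-almost every line $z+\R\tau$ lies in the set where $Y_2=Y_1X_1$ and $(Y_1-1)(X_2,X_3)=0$. On such a line either $X_1$ is constant, or $Y_1$, $X_2$ and $X_3$ all vanish. So for smooth compactly supported $h$, the functions $Y_1h(X_1)$, $X_2h(X_1)$ and $X_3h(X_1)$ are affine on these lines. By part (a) they have $\nu$-mean zero. Conditionally on $X_1$, therefore, the event $Y_1=1$ has probability $1/2$. On that event the conditional mean of $\hat\kappa$ is $\varsigma X_1$, and $\mathcal B(\varsigma X_1,X_1)=0$. Thus $\nu$-a.e.\ we have $\varsigma X_1=\hat\omega$ with $\omega\in\Delta$ and $\mathcal B(\hat\omega,\hat\omega)=0$, so that $\varsigma\Lambda X_1\in K$. With Lemma~\ref{lem:equi} this proves (R2).

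Applying Lemma~\ref{lem:rep} once for an elliptic system, and twice for a semialgebraic set, we arrive at the following result.

\begin{theorem}\label{th:wells}
Let $K\subset\R^{2\times m}$ be an elliptic system with any finite number of wells, or a compact semialgebraic set. Then there is an elliptic system $\wK=V_+\cup V_-$ of two wells, in some space $\R^{2\times m'}$, such that
\[
K^{qc}=\{\bF:(\bF,0)\in\wK^{qc}\},\qquad K^{rc}=\{\bF:(\bF,0)\in\wK^{rc}\}.
\]
For an elliptic system of $N$ wells, $V_\pm$ are given by \eqref{eq:wells}, with $m'=m+(2N+1)(2m+1)$. They are rational if the wells of $K$ are.
\end{theorem}

\section{The $G$-closure of $N$ phases in terms of that of two phases}\label{sec:G}

We now pass between wells and effective tensors. The connection between two-well energies and two-phase composites is well known \cite{Kohn,Milton21}, and we need the following version of it.

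Let $V_\pm=\bA_\pm+V_\pm^0$ be an elliptic system $\wK$, with null Lagrangian $T$. Add one more potential, with gradient $\bg=(g_1,g_2)$. Define symmetric tensors $\bB$ and $\bM_\pm$, acting on $\bE=(\bF,\bg)$, by
\begin{equation}\label{eq:M}
\bE\cdot\bB\bE=T(\bF)+C'|\bg|^2,\qquad
\bE\cdot\bM_\pm\bE=\bE\cdot\bB\bE+C\dist^2(\bF-g_1\bA_\pm,V_\pm^0).
\end{equation}
Taking first $C$ and then $C'$ large makes $\bM_\pm$ positive definite. All three tensors can be taken rational if the wells are. The form of $\bB$ is quasiconvex and $\bM_\pm\ge\bB$. So the energy minimization principle gives the translation bound
\begin{equation}\label{eq:bound}
\bM^*\ge\bB\qquad\text{for all }\bM^*\in G(\bM_+,\bM_-).
\end{equation}
We say that the bound is \emph{attained at the loading} $\bE_0$ if $\bE_0\cdot\bM^*\bE_0=\bE_0\cdot\bB\bE_0$ for some $\bM^*$ in the $G$-closure. In view of \eqref{eq:bound} this is the same as $\bM^*\bE_0=\bB\bE_0$.

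Consider a trial field $(\bF,\bg)$ with mean $\bE_0=(\bF_0,\be_1)$, in a geometry with phase sign $s(\bx)$. Its energy exceeds $\bE_0\cdot\bB\bE_0$ by
\[
C'\av{|\bg-\be_1|^2}+C\av{\dist^2(\bF-g_1\bA_{s},V_{s}^0)} .
\]
The $G$-closure is compact, so we conclude that
\begin{equation}\label{eq:attain}
\text{the bound \eqref{eq:bound} is attained at }(\bF_0,\be_1)\quad\Longleftrightarrow\quad\bF_0\in\wK^{qc}.
\end{equation}

Conversely, the problem \eqref{eq:cell} can be written as a system of wells. Let $\bR$ be the rotation by $90^\circ$, and let $\bE_\alpha$, $\alpha=1,\dots,2m$, be the standard basis of $\R^{2\times m}$. Introduce $m$-component potentials $\bu_\alpha,\mathbf v_\alpha$, and scalar potentials $p_i,p_i'$ for $i=1,\dots,N$, now including their linear parts. The $j$th well is defined by
\begin{equation}\label{eq:Gwells}
\bR\nabla\mathbf v_\alpha=\bL_j\nabla\bu_\alpha\quad\text{for all }\alpha,\qquad
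\nabla p_i+\bR\nabla p_i'=\delta_{ij}\be_1\quad\text{for all }i.
\end{equation}
The union $K$ of these wells is elliptic, with null Lagrangian
$\sum_\alpha\nabla\bu_\alpha\cdot\bR\nabla\mathbf v_\alpha-\sum_i\nabla p_i\cdot\bR\nabla p_i'$.
Let $\bF(\bff,\bL)$ be the mean gradient specified by
\[
\av{\nabla\bu_\alpha}=\bE_\alpha,\qquad \bR\av{\nabla\mathbf v_\alpha}=\bL\bE_\alpha,\qquad
\av{\nabla p_i}=f_i\be_1,\qquad \av{\nabla p_i'}=0 .
\]
Any $N$-phase geometry gives an exact solution of \eqref{eq:Gwells} with mean $\bF(\bff,\bL^*)$. One solves \eqref{eq:cell} for each $\bE_\alpha$, and takes the Helmholtz decomposition of each $\chi_i\be_1$. In the other direction, take an approximate solution with mean $\bF(\bff,\bL)$, and assign to each point the phase of a nearest well. The second equation in \eqref{eq:Gwells} shows that the volume fractions tend to $\bff$. The first, with the coercivity of \eqref{eq:cell}, shows that the effective tensors tend to $\bL$. As $K^{qc}$ is closed,
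\[
(\bff,\bL)\in\CG(\bL_1,\dots,\bL_N)\quad\Longleftrightarrow\quad\bF(\bff,\bL)\in K^{qc}.
\]
Combining this with Theorem~\ref{th:wells} and \eqref{eq:attain}, and putting $\bE(\bff,\bL)=(\bF(\bff,\bL),0,\be_1)$, gives the next theorem.

\begin{theorem}\label{th:G}
Let $\bL_1,\dots,\bL_N$ be any phases, with any number of coupled potentials. There are two symmetric positive definite tensors $\bM_+$ and $\bM_-$, a tensor $\bB$ satisfying \eqref{eq:bound}, and an injective affine map $\bE(\bff,\bL)$, all given explicitly above, such that $\CG(\bL_1,\dots,\bL_N)$ is the set
\[
\bigl\{(\bff,\bL):\ \bM^*\bE(\bff,\bL)=\bB\bE(\bff,\bL)\ \text{ for some }\bM^*\in G(\bM_+,\bM_-)\bigr\}.
\]
\end{theorem}

Only composites with equal volume fractions of the two phases contribute, since $\av{s}=\sum_k\av{o_k}\to0$. By Theorem~\ref{th:wells}, the quasiconvex hull of any compact semialgebraic set is likewise a section of the set of loadings at which a two-phase translation bound is attained. This includes the rotation-invariant wells of planar martensites.

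\section{A pair of phases for which attainability is undecidable}\label{sec:undec}

To apply the reduction we need a system of many wells that encodes a hard problem. We construct a finite one, involving only the directions $\be_1$ and $\be_2$, in a form that will also serve in Section~\ref{sec:scalar}. The consequence for two phases is Theorem~\ref{th:undec}.

Let $\N=\{0,1,2,\dots\}$. Let $\CP$ be the space of real polynomials of degree at most $D$ in $r$ variables, with the Euclidean norm of the coefficients. Call $p\in\CP$ \emph{admissible} if $|p|\le1$ and $p(\bl)\ge0$ for all $\bl\in\N^r$. Fix a rational simplex $\Delta\subset\{\omega\in\CP:\omega(0)\ge0\}$ that contains all $\omega$ with $|\omega|\le1$ and $\omega(0)\ge0$. As before we write $\hat\omega=(1,\omega)$.

Take the directed graph made of $r$ directed triangles having just the vertex $0$ in common. An arc $c$ runs from $c^-$ to $c^+$, and $d_u$ is the number of arcs leaving the vertex $u$. To the arc leaving $0$ in the $i$th triangle attach the operator $S_c$ on $\CP$ that shifts the $i$th variable by one and multiplies by a positive rational constant, chosen so that $\|S_c\|\le1$. To the other arcs attach the identity. Each $S_c$ preserves admissibility. We let $S_c$ act on $\R\times\CP$ by leaving the first factor unchanged.

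Our matrices are $(\be_1\otimes X,\be_2\otimes Y)$. The vector $X$ has a block $P_u=(\theta_u,\omega_u)\in\R\times\CP$ for each vertex, and $Y$ has an entry $y_c$ for each arc. Let $\mathbf 1_c$ be the unit vector of the arc $c$. The finite set $K$ has two points for each arc $c$ and each vertex $\kappa$ of $\Delta$:
\begin{align}
&P_u=\hat\kappa,\qquad Y=2\,\mathbf 1_c-\frac1{d_u}\sum_{c'\text{ leaving }u}\mathbf 1_{c'},\qquad\text{where }u=c^+;\label{eq:typeI}\\
&P_{c^-}=2\hat\kappa,\qquad P_{c^+}=-S_c\hat\kappa,\qquad Y=\mathbf 1_c .\label{eq:typeII}
\end{align}
Blocks not mentioned are zero. Let $\bF_c(\omega)$ be the matrix with $P_{c^+}=\hat\omega$ and $Y=\mathbf 1_c$. Fix an arc $c_0$ entering $0$, and put $\bF(p)=\bF_{c_0}(p)$.

\begin{proposition}\label{prop:finite}
Let $|p|\le1$. If $p$ is admissible then $\bF(p)\in K^{rc}$. If $\bF(p)\in K^{qc}$ then $p$ is admissible.
\end{proposition}

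\begin{proof}
Let $\omega$ be admissible and let $u=c^+$. Split $\bF_c(\omega)$ with normal $\be_2$. Give weight $1/2$ to the value of $Y$ in \eqref{eq:typeI}, and weight $1/(2d_u)$ to each $\mathbf 1_{c'}$ with $c'$ leaving $u$. Now split each part with normal $\be_1$. The first part goes to the points \eqref{eq:typeI}, weighted by the barycentric coordinates of $\omega$. Half of the part with $Y=\mathbf 1_{c'}$ goes, with the same weights, to the points \eqref{eq:typeII} of the arc $c'$. The other half goes to $\bF_{c'}(S_{c'}\omega)$. After $n$ such rounds a mass $4^{-n}$ remains outside $K$, in a fixed bounded set. This proves the first statement.

For the second, apply Lemma~\ref{lem:heat} to an approximate solution, with $\bar z$ corresponding to $\bF(p)$. The points of $K$ satisfy the biaffine equations
\[
\sum_u\theta_u=1,\qquad \sum_cy_c=1,\qquad y_cP_u=0\quad\text{unless $u$ is an end of $c$}.
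\]
Two distinct arcs have at most one end in common. So the solution set is a finite union of affine spaces of two kinds. On $\mathcal Z_c$ we have $Y=\mathbf 1_c$, and only the blocks at the ends of $c$ can be nonzero. On $\mathcal Z_u$ only the block $P_u$ is nonzero, $\theta_u=1$, and $Y$ is supported on the arcs that meet $u$. By Lemma~\ref{lem:heat}(c), $\mu$-almost every line $z+\R\tau$ lies in one of these spaces.

Fix a smooth function $\psi$, with bounded first and second derivatives, that vanishes on $[0,\infty)$ and has $\psi''>0$ on $(-\infty,0)$. For a vertex $u$, and for arcs $c'$ leaving it, define the linear forms
\[
\alpha_u(Y)=\sum_{c\text{ entering }u}y_c,\qquad \gamma_{c'}(Y)=y_{c'}+\frac{\alpha_u(Y)}{2d_u}.
\]
We claim that these are nonnegative $\mu$-a.e.\ on $\mathcal Z_u$. Let $\gamma$ be any one of them, and put $\beta=\theta_u\psi(\gamma(Y))$. This vanishes on $K$, at $\bar z$, and on every one of the affine spaces other than $\mathcal Z_u$. On $\mathcal Z_u$ it equals the convex function $\psi(\gamma)$. So Lemma~\ref{lem:heat}(a) gives $\partial_\tau^2\beta=0$ $\mu$-a.e. Since $\psi'$ vanishes wherever $\psi''$ does, also $\partial_\tau\beta=0$ $\mu$-a.e. By part (b), $\beta=0$ $\mu$-a.e., which is the claim.

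Next put $g(\theta,\omega)=\psi(\omega(0))$, and define functions $h_u$ on $\R\times\CP$ by iterating
\begin{equation}\label{eq:hu}
h_u(P)=g(P)+\frac1{2d_u}\sum_{c'\text{ leaving }u}h_{c'^+}\bigl(\tfrac12S_{c'}P\bigr).
\end{equation}
The resulting series converges geometrically, together with two derivatives. Each $h_u$ is convex, nonnegative and Lipschitz, and vanishes at $0$. Consider
\[
\Phi=\sum_cy_c\,h_{c^+}\bigl(P_{c^+}+\tfrac12S_cP_{c^-}\bigr).
\]
On $\mathcal Z_c$ this is convex, and it vanishes at the points \eqref{eq:typeII}. On $\mathcal Z_u$, by \eqref{eq:hu},
\[
\Phi=\alpha_u(Y)\,g(P_u)+\sum_{c'\text{ leaving }u}\gamma_{c'}(Y)\,h_{c'^+}\bigl(\tfrac12S_{c'}P_u\bigr).
\]
This vanishes at the points \eqref{eq:typeI}. It is affine in $Y$, and it is convex in $X$ wherever $\alpha_u$ and the $\gamma_{c'}$ are nonnegative. Hence $\partial_\tau^2\Phi\ge0$ $\mu$-a.e., and Lemma~\ref{lem:heat}(a) gives
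\[
h_0(\hat p)=\Phi(\bar z)\le\int\Phi\,d\nu=0 .
\]
For each $\bl\in\N^r$, the series for $h_0(\hat p)$ contains a term $C_1\psi(C_2\,p(\bl))$ with $C_1,C_2>0$. It comes from a path going $\ell_i$ times around the $i$th triangle. All terms are nonnegative, so $p(\bl)\ge0$.
\end{proof}

By the theorem of Davis, Putnam, Robinson and Matiyasevich \cite{Mat}, there is a polynomial $\Pi(v,\bl)$ with integer coefficients such that no algorithm decides, given $v\in\N$, whether $\Pi(v,\cdot)$ has a zero in $\N^r$. Fix this $r$, and take $D=2\deg\Pi$. A small positive rational multiple of $\Pi(v,\cdot)^2-1$ is admissible exactly when there is no zero. Thus admissibility of rational $p\in\CP$ is undecidable.

Observe also that, for real $v\ge0$, some positive multiple of $(\ell_1-v)(\ell_1-v-1)$ is admissible exactly when $v\in\N$. So $\N$ is first-order definable from the set of admissible polynomials. By Wilkie's theorem \cite{Wilkie}, a subset of $\R$ that is first-order definable from the field operations and the exponential is a finite union of points and intervals.

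Apply Theorem~\ref{th:wells} and \eqref{eq:M} to $K$. By \eqref{eq:attain} and Proposition~\ref{prop:finite}, for $|p|\le1$ the bound is attained at $(\bF(p),0,\be_1)$ if and only if $p$ is admissible. In that case it is already approached by laminates. We have proved the following.

\begin{theorem}\label{th:undec}
There are two symmetric positive definite tensors $\bM_+$ and $\bM_-$ and a translation bound $\bM^*\ge\bB$, all with rational entries, having these properties.
\begin{itemize}
\item[\rm(i)] No algorithm decides whether the bound is attained at a given rational loading $\bE_0$. Equivalently, for the two-well energy $W(\bE)=\min_\pm\bE\cdot\bM_\pm\bE$, no algorithm decides whether $QW(\bE_0)=\bE_0\cdot\bB\bE_0$. The same is true with $RW$ in place of $QW$.
\item[\rm(ii)] The set $G(\bM_+,\bM_-)$ is not semialgebraic. It cannot be defined by any finite formula built from real constants, arithmetic operations, exponentials, logarithms, inequalities and quantifiers over real variables.
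\end{itemize}
\end{theorem}

The theorem carries over to every higher dimension. Add to both energies the squares of the derivatives in the new directions, and integrate the bound over two-dimensional slices.

\section{The conductivity function of two anisotropic phases}\label{sec:scalar}

We return to a single potential. The coupling between potentials is now replaced by the freedom to vary the conductivities. We show that the fourth-order term in the contrast contains all the tests used above. The outcome is stated in Theorem~\ref{th:scalar}.

Write $\bs_1=\bs_0+\lambda\bd$ and $\bs_2=\bs_0-\lambda\bd$, where $\bs_0$ is symmetric and positive definite and $\bd$ is any real $2\times2$ matrix. Let $s=\chi_1-\chi_2$. Let $\bG$ be the Fourier multiplier that vanishes on constants and equals $\bG(\bn)=\bn\otimes\bn/(\bn\cdot\bs_0\bn)$ at frequencies parallel to $\bn$. The standard expansion \cite[Chapter 14]{MiltonBook} is
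\begin{equation}\label{eq:series}
\bs^*=\bs_0+\sum_{i\ge1}\lambda^i\bC_i(\bs_0,\bd),\qquad
\bC_i=(-1)^{i-1}\av{s\bd\,(\bG s\bd)^{i-1}} .
\end{equation}
It converges uniformly in the geometry for small $\lambda$. So when conductivity functions converge pointwise, their coefficients $\bC_i$ converge too. Every sequence of geometries has a subsequence along which the functions converge, since they are analytic and locally bounded.

The \emph{spectral measure} of a real periodic field $(f_k)$ is the symmetric matrix-valued measure on directions that gives each nonzero frequency $\boldsymbol\xi$ the mass $\mathrm{Re}\,[\hat f_k(\boldsymbol\xi)\overline{\hat f_l(\boldsymbol\xi)}]$. It is positive semidefinite. Its weak limits are the periodic version of Tartar's $H$-measures \cite{Tartar90}. We label the direction $(q,1)$ by $q$, so that $\be_1$ and $\be_2$ correspond to $q=\infty$ and $q=0$.

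Let $\bA_j=(\be_1\otimes X_j,\be_2\otimes Y_j)$, $j=1,\dots,N$, be the points of the set $K$ of Section~\ref{sec:undec}, and take $I$, $q_k$ and $\bn_k$ as in \eqref{eq:nk}. For admissible $p$, run the infinite laminate of Proposition~\ref{prop:finite}. Then divide the part that ends at $\bA_j$ into equal parts labelled $j$ and $-j$, with normal $\be_1$. To each stage of this process attach the vector of conditional probabilities of the final label $k\in I$. Let $\bff(p)$ be its initial value. Let $\bH^{(i)}(p)$ be the sum of the covariances of its increments over all splittings with normal $\be_i$, each weighted by the probability of reaching that splitting.

These quantities are polynomials in $p$ with rational coefficients. Indeed, as functions of the starting point $\bF_c(\omega)$, they are bounded solutions of recursions
\[
\Theta_c(\omega)=\Theta_c^0(\omega)+\frac1{4d_{c^+}}\sum_{c'\text{ leaving }c^+}\Theta_{c'}(S_{c'}\omega).
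\]
Here $\Theta^0_c$ has rational coefficients. It is affine for $\bff$, and consequently of degree at most two for $\bH^{(i)}$. The recursion is a contraction in the supremum norm, and it acts by a rational map on polynomials of degree at most two. Its unique bounded solution is therefore such a polynomial. We use these polynomials to define $\bff(p)$ and $\bH^{(i)}(p)$ for all $p\in\CP$. For admissible $p$ the construction gives
\begin{equation}\label{eq:ident}
\begin{gathered}
\sum_kkf_k=0,\qquad \sum_kf_k\bA_{|k|}=\bF(p),\qquad
H^{(1)}_{kl}+H^{(2)}_{kl}=\delta_{kl}f_k-f_kf_l,\\
\sum_lH^{(2)}_{kl}\,l=0,\qquad \sum_lH^{(2)}_{kl}X_{|l|}=0,\qquad \sum_lH^{(1)}_{kl}Y_{|l|}=0 .
\end{gathered}
\end{equation}
The admissible set has interior points, since it contains all small polynomials with positive coefficients. So \eqref{eq:ident} holds for every $p$. With $\bG_k=\bG(\bn_k)$, we now propose the rational functions
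\begin{equation}\label{eq:model}
\begin{gathered}
\bC_1=0,\qquad \bC_2=-\sum_kf_k(p)\,\bd\bG_k\bd,\qquad \bC_3=0,\\
\bC_4=-\sum_{k,l}\sum_{i=1}^2H^{(i)}_{kl}(p)\,\bd\bG_k\bd\,\bG(\be_i)\,\bd\bG_l\bd .
\end{gathered}
\end{equation}

Suppose first that $p$ is admissible. Realize finitely many of the splittings by layering at successively finer scales, and label the unfinished part arbitrarily. In each layering the increment of the probability vector tends weakly to zero and has direction $\be_i$. It therefore adds its covariance to the spectral measure at $\be_i$. In this way we obtain partitions of the cell into sets $\Omega_k$, with volumes tending to $f_k$. The spectral measures of their indicator functions tend to the measure $\bH^0$ that has mass $\bH^{(1)}$ at $\be_1$ and mass $\bH^{(2)}$ at $\be_2$. Fill $\Omega_k$ with much finer layers of the two phases, in equal proportions and with normal $\bn_k$. Then $s1_{\Omega_k}$ has direction $\bn_k$. Hence $\bG s-\sum_k\bG_k\,s1_{\Omega_k}\to0$ in $L^2$, and $\av{s1_{\Omega_k}}\to0$. Substitute this for the two outermost operators $\bG$ in \eqref{eq:series}, and use $s^2=1$. The coefficients tend to \eqref{eq:model}.

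Conversely, let $|p|\le1$, and suppose that along some sequence of geometries the first four coefficients tend to \eqref{eq:model}. Take $\bd=\mathbf v\otimes\mathbf w$. Then $\bC_i$ is $\bd$ times $(-1)^{i-1}\av{s(gs)^{i-1}}$, where $g$ is the scalar multiplier $(\mathbf v\cdot\bn)(\mathbf w\cdot\bn)/(\bn\cdot\bs_0\bn)$. As functions of $q$, these multipliers fill an open subset of the real members of the family
\begin{equation}\label{eq:family}
g(q)=c_0+\frac{c_1}{q-\zeta}+\frac{c_2}{q-\zeta'},\qquad \Imag\zeta>0>\Imag\zeta',\quad c_0,c_1,c_2\in\mathbb C .
\end{equation}
The real members are those with $\zeta'=\bar\zeta$, $c_2=\bar c_1$ and $c_0$ real. Any identity that is holomorphic in the five parameters therefore extends to the whole family. The family spans a dense set of continuous functions of the direction.

From $\bC_1$ and $\bC_2$ we see that $\av{s}\to0$, and that the spectral measure of $s$ tends to the measure with masses $f_k$ at the points $q_k$. Let $o_k$ be obtained from $s$ by a smooth real multiplier, depending only on the direction, that equals one near $q_k$ and zero near the other $q_l$. Then $o_k$ has direction $\bn_k$. It is bounded in $L^4$, by Mikhlin's theorem. Also $\sum_ko_k-s\to0$ and $gs-\sum_kg(q_k)o_k\to0$ in $L^2$. Put
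\[
\rho_k=s\,o_k ,
\]
and pass to a subsequence along which the spectral measure of $(\rho_k)$ tends to a limit $\bH$. We have $\av{\rho_k}\to f_k$ and $\av{\rho_k\rho_l}=\av{o_ko_l}\to\delta_{kl}f_k$. By \eqref{eq:ident}, $\bH$ and $\bH^0$ have the same total mass. The condition on $\bC_4$ says that their difference $\bH'=\bH-\bH^0$ satisfies
\begin{equation}\label{eq:cubic}
\sum_{k,l}g(q_k)g(q_l)\int g\,dH'_{kl}=0
\end{equation}
for all $g$ in \eqref{eq:family}.

We claim that $\bH'=0$. As $\epsilon\downarrow0$, the function $-i\epsilon/(q-q_k-i\epsilon)$ tends boundedly to the indicator $1_{q_k}$ of the point $q_k$. So \eqref{eq:cubic} holds for $g=c\,1_{q_k}+h$, where $h=c_0+c_2/(q-\zeta')$. The coefficient of $c^2$ gives
\[
\int h\,dH'_{kk}+2\sum_lh(q_l)\,H'_{kl}(\{q_k\})=0 .
\]
The measures are real, so this also holds for $\bar h$, and hence for all continuous $h$. Thus $H_{kk}$ agrees with $H_{kk}^0$ away from the points $q_l$. Since $H_{kk}$ is positive and has the same total mass as $H^0_{kk}$, it has no mass at those points. So it is carried by $\{0,\infty\}$, and by positive semidefiniteness so is all of $\bH$. Therefore $\bH'$ has masses $\mathbf D$ at $0$ and $-\mathbf D$ at $\infty$, for some symmetric matrix $\mathbf D$. Now \eqref{eq:cubic} reads
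\[
[g(0)-g(\infty)]\sum_{k,l}D_{kl}\,g(q_k)g(q_l)=0 .
\]
The first factor is not identically zero on the family, so the second is. Letting $g$ tend to $c_1 1_{q_k}+c_21_{q_l}$ gives $\mathbf D=0$. This proves the claim.

By \eqref{eq:ident} it follows that $\rho=\sum_kk\rho_k$ has direction $\be_1$. Also $s\rho=\sum_kko_k$. Proposition~\ref{prop:rigid} applies, with the scalar fields $\rho$ and $o_k$, and gives $o_ko_l\to0$ in measure for $k\ne l$. As $\sum_k\rho_k\to1$, the vector $(\rho_k)$ approaches the set of coordinate unit vectors in measure, and hence in $L^2$. So the field $\sum_k\rho_k\bA_{|k|}$ approaches $K$ in $L^2$. By \eqref{eq:ident} its mean tends to $\bF(p)$, and after subtracting the mean its $X$ and $Y$ parts have directions $\be_1$ and $\be_2$. It is therefore an approximate solution, up to an error tending to zero. By Proposition~\ref{prop:finite}, $p$ is admissible. In summary, we have our last theorem.

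\begin{theorem}\label{th:scalar}
Let $p\in\CP$ with $|p|\le1$. The rational functions \eqref{eq:model} are the first four coefficients in the expansion \eqref{eq:series} of a two-dimensional two-phase conductivity function if and only if $p\ge0$ on $\N^r$. Consequently no algorithm decides whether four given rational functions, with rational coefficients, are the first four coefficients of such a conductivity function.
\end{theorem}

So the restrictions that geometry imposes on $\bs^*(\bs_1,\bs_2)$, about which Milton asked, are rich enough to express Hilbert's tenth problem. This is in sharp contrast to the case of two isotropic phases, and to that of polycrystals. The theorems concern exact statements, and they do not rule out approximation to any prescribed accuracy. They also leave some natural questions open. We do not know whether the third-order term alone is undecidable, nor how few potentials suffice in Theorem~\ref{th:undec}. In particular, the theorem does not cover planar elasticity, which has two potentials.

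\appendix
\section{Appendix: Proof of Lemma \ref{lem:heat}}

Put $D_1=\sqrt{\epsilon_n}\,\partial_1$ and $D_2=\partial_2$. By Parseval's identity, for any periodic $f$,
\[
\|D_1f(t)\|_*^2=\sum_{\boldsymbol\xi\ne0}\frac{\epsilon_n\xi_1^2\,|\hat f(\boldsymbol\xi)|^2}{2(\epsilon_n\xi_1^2+\xi_2^2)},\qquad
\|D_2f(t)\|_*^2=\sum_{\boldsymbol\xi\ne0}\frac{\xi_2^2\,|\hat f(\boldsymbol\xi)|^2}{2(\epsilon_n\xi_1^2+\xi_2^2)} .
\]
On the spectrum of $X$ we have $|\xi_2|\le2\epsilon_n|\xi_1|$, and on that of $Y$ we have $|\xi_1|\le C|\xi_2|$. Hence both $\|D_2X(t)\|_*^2$ and $\|D_1Y(t)\|_*^2$ are $O(\epsilon_n)$. This includes \eqref{eq:small}.

For $\Phi\in C_c^2$, differentiating $\av{\Phi(Z(t))}$ in $t$ and integrating by parts gives
\begin{equation}\label{eq:preito}
\av{\Phi(Z)}-\Phi(\bar z)=\int_0^\infty\sum_{i=1}^2\bigl\langle\Phi''(Z(t))[D_iZ(t),D_iZ(t)]\bigr\rangle\,dt .
\end{equation}
Define $\mu^n$ as the sum of two measures. The first is the image of $|D_1X(t)|^2\,d\bx\,dt$ under the map that sends $(\bx,t)$ to $Z(t)$ and the unit vector along $(D_1X(t),0)$. The second is defined in the same way from $(0,D_2Y(t))$. The total mass of $\mu^n$ is $\frac12\av{|Z-\bar z|^2}+o(1)$. Pass to a subsequence along which the distribution of $Z$ tends to $\nu$, and $\mu^n$ tends to $\mu$ against compactly supported continuous functions. The terms of \eqref{eq:preito} that contain $D_2X$ or $D_1Y$ tend to zero. So \eqref{eq:ito} holds for all $\Phi\in C_c^2$.

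To prove (a), apply this to $\zeta(|z|/R)\Phi$. Here $\zeta$ is smooth and nonincreasing, equal to one on $[0,1]$ and to zero on $[2,\infty)$. The terms containing derivatives of $\zeta$ contribute at most $C\mu\{|z|\ge R\}$, which tends to zero as $R\to\infty$. The remaining term on the right converges by monotone convergence. The left side converges because $\nu$ has a finite second moment.

To prove (b), put $\Psi=\beta^2/(1+\beta^2)$. Part (a) with $\Phi=\Psi$ gives $\int\Psi\,d\nu=0$. Then part (a) with $\Phi=|z|^2\Psi$ gives $2\int\Psi\,d\mu=0$.

To prove (c), note that $\partial_\tau^2\beta=0$. Part (a) with $\Phi=\beta$ gives $\beta(\bar z)=0$. With $\Phi=(1+\beta^2)^{1/2}$ it gives $\partial_\tau\beta=0$ $\mu$-a.e. By (b), $\beta=0$ $\mu$-a.e., and $\beta$ is affine on each line $z+\R\tau$.

Finally, part (a) with $\Phi=|z-\bar z|^2$ shows that the total mass of $\mu$ is $\frac12\int|z-\bar z|^2\,d\nu$. By equi-integrability this is the limit of the total masses of the $\mu^n$. So no mass escapes to infinity, and $\mu^n\to\mu$ against all bounded continuous functions. Taking the function $(g(z)\cdot\tau_Y)^2$ gives (d).

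\end{document}
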